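\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fU}{\mathfrak U}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\tM}{\widetilde M}
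\newcommand{\vir}{\mathrm{vir}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\spe}{\mathrm{sp}}

\title[Logarithmic Gromov--Witten invariants]{Symplectic and algebraic logarithmic Gromov--Witten invariants coincide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Logarithmic Gromov--Witten invariants are constructed, in every genus, for a closed symplectic manifold with a normal crossing divisor. No positivity is assumed. For projective pairs they are shown to equal the invariants of Gross--Siebert and Abramovich--Chen, which therefore depend only on the symplectic deformation class of the pair. The main tool is a virtual pull-back from the algebraic stack of nodal curves with line bundles and sections to moduli spaces of pseudo-holomorphic curves. It turns identities between cycles on that stack into theorems about symplectic manifolds. Applications include a decomposition formula for normal crossing degenerations and the quantum Lefschetz theorem for symplectic hypersurfaces.
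\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Curves with prescribed tangency to a divisor are counted in both algebraic and symplectic geometry. The algebraic counts are defined for normal crossing divisors by means of stable logarithmic maps \cite{GS,Chen,AC}, and they are the input of degeneration formulas and of mirror constructions. The symplectic counts rest on compactifications in which a curve that falls into the divisor remembers a section of the normal bundle. Daemi and Fukaya \cite{DF} use such a compactification for Floer theory in the complement of a divisor of arbitrary sign, and they point to the foundations of relative Gromov--Witten theory as a further goal.

The two theories have been developed by unrelated methods. This paper gives a single construction which contains the algebraic theory and applies to every symplectic pair.

\subsection{Statement of Results}

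Homology has rational coefficients throughout. For a compact space it means Steenrod homology, the dual of \v Cech cohomology.

\begin{definition}\label{def:nc}
A \emph{normal crossing divisor} in a closed symplectic manifold $(X,\omega)$ is a transverse collection $D=(D_1,\dots,D_k)$ of closed submanifolds of codimension two, all of which are almost complex for some $\omega$-tame $J$. Two such pairs are \emph{deformation equivalent} if, after a diffeomorphism identifying the divisors, they are joined by a path $(\omega_\tau,J_\tau)$ with the same properties.
\end{definition}

Smooth symplectic divisors and simple normal crossing divisors in K\"ahler manifolds are examples. So are the divisors of \cite{FMZ}, after a deformation of $\omega$. For fixed $\omega$, the structures $J$ in the definition form a convex set under the Cayley transform, so the choice of $J$ carries no information.

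\begin{definition}
A \emph{type} $\Gamma$ consists of a genus $g$, a number $n$ of marked points, a class $\beta\in H_2(X;\mathbb Z)$ and integers $m_{ji}\ge0$ with $\sum_{j=1}^n m_{ji}=\beta\cdot D_i$. We write $D(j)$ for the intersection of those $D_i$ with $m_{ji}>0$.
\end{definition}

\begin{introthm}\label{thm:main}
Let $D$ be a normal crossing divisor in a closed symplectic manifold $X$, and let $\Gamma$ be a type. For every tame $J$ adapted to $D$ (Section \ref{sec:adapted}) there is a compact Hausdorff space $\Mbar^{\log}_\Gamma(X,D)$. It contains, as an open subset, the stable maps with smooth domain and $u^*D_i=\sum_jm_{ji}p_j$ for all $i$. It carries a virtual class of real dimension
\[
2\big((\dim_\C X-3)(1-g)+n+c_1(X)\cdot\beta-\textstyle\sum_i\beta\cdot D_i\big)
\]
with the following properties.
\begin{enumerate}
\item[(a)] Its image in $H_*(\Mbar_{g,n}\times\prod_jD(j))$ depends only on the deformation class of $(X,\omega,D)$. (The first factor is omitted if $2g-2+n\le0$.)
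\item[(b)] If $(X,D)$ is projective and $J$ is its complex structure, then the space is the coarse moduli space of stable logarithmic maps, and the class is the cycle class of the virtual class of \cite{GS,Chen,AC}.
\end{enumerate}
In particular, the algebraic logarithmic Gromov--Witten invariants of a simple normal crossing pair are symplectic deformation invariants, in all genera.
\end{introthm}

Theorem \ref{thm:main} is a case of a general statement, Theorem \ref{thm:transfer}, which transfers identities from algebraic geometry to symplectic geometry. Here are two further cases. Absolute invariants always mean the case $D=\emptyset$ of our construction.

\begin{introthm}\label{thm:deg}
Let $\pi:\cX\to\Delta$ be a symplectic normal crossing degeneration (Example \ref{ex:deg}), with smooth fibers $X_t$ for $t\neq0$, and let $\beta\in H_2(\cX)$. After push-forward to $\Mbar_{g,n}\times\cX^n$,
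\[
\sum_{\beta'\mapsto\beta}[\Mbar_{g,n}(X_t,\beta')]^{\vir}=\sum_\rho m_\rho\,[\Mbar^{\log}_\rho(X_0,\beta)]^{\vir}.
\]
The right side is the finite sum over rigid tropical curves $\rho$, with the multiplicities $m_\rho$, that occurs in the algebraic decomposition formula of \cite{ACGS}.
\end{introthm}

\begin{introthm}\label{thm:lef}
Let $D\subset X$ be a smooth symplectic divisor dual to a positive multiple of $[\omega]$, and let $L$ be the associated line bundle. For a tame $J$ adapted to $D$,
\[
\sum_{\beta'\mapsto\beta}[\Mbar_{0,n}(D,\beta')]^{\vir}=e\big(H^0(C,u^*L)\big)\cap[\Mbar_{0,n}(X,\beta)]^{\vir}
\]
in the homology of $\Mbar_{0,n}(X,\beta)$. Consequently every symplectic hypersurface of $\C P^N$ has the same genus zero invariants as a smooth algebraic hypersurface of the same degree, if the insertions come from $\C P^N$ and curve classes of the same degree are summed.
\end{introthm}

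For example, every symplectic quintic in $\C P^4$ has $2875$ virtual lines, whether or not it is isotopic to an algebraic one. Corollary \ref{cor:DR} extends Pixton's formula for double ramification cycles to all symplectic targets.

Symplectic invariants relative to a smooth divisor go back to Li--Ruan \cite{LR} and Ionel--Parker \cite{IP}; see \cite{FZ} for a discussion of their foundations. For normal crossing divisors there are the work of Ionel \cite{Io}, the compactness theorem of Farajzadeh-Tehrani \cite{FT}, and B.~Parker's invariants of exploded manifolds \cite{Pa1,Pa2}, which satisfy a gluing formula. Thus the existence of some symplectic theory for normal crossings is not new. For $D=\emptyset$, the comparison with algebraic geometry is due to Li--Tian \cite{LT} and Siebert \cite{Si}. To my knowledge Theorem \ref{thm:main}(b) has not been proved for any symplectic construction with $D\neq\emptyset$, and Theorem \ref{thm:transfer} is also new.

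Only closed curves are considered here. The classes are not compared with those of \cite{LR,IP,Io,Pa2}, and the terms of Theorem \ref{thm:deg} are not split further into contributions from the components of $X_0$.

\section{Main idea of the construction}\label{sec:idea}

A divisor $D_i$ is the zero set of a section $s_i$ of a line bundle $L_i$. For suitable $J$ this section is pseudo-holomorphic with respect to a connection. A pseudo-holomorphic curve $u:C\to X$ then determines holomorphic line bundles $u^*L_i$ with holomorphic sections $u^*s_i$. These are algebraic objects, whatever $X$ is. We obtain a continuous map
\[
p:\Mbar_{g,n}(X,\beta)\longrightarrow\fM(\cA),\qquad \cA=[\C/\C^*]^k,
\]
where $\fM(\cA)$ is the algebraic stack of nodal curves with $k$ line bundles and sections.

Tangency conditions, and the extra data carried by components inside $D$, involve only these bundles and sections. They are encoded in an algebraic stack that is finite over $\fM(\cA)$. We define $\Mbar^{\log}_\Gamma(X,D)$ by base change along $p$. Its compactness then follows from ordinary Gromov compactness.

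The stack $\fM(\cA)$ is very singular, and we never perturb it. Instead we construct a Kuranishi chart \emph{relative} to it. The curves in $X$ that induce given bundles and sections are the pseudo-holomorphic sections of a smooth fibration over $C$, with vertical tangent bundle $TX(-\log D)$. No tangency condition remains in this problem, and its target does not degenerate at a node of $C$. The usual gluing theorem therefore applies. A relative chart defines a pull-back $p^!$ on homology, and the virtual class is the pull-back of an algebraic fundamental class.

We close this section with the sources of these ideas. In algebraic geometry, working relative to $\fM(\cA)$ is the method of Abramovich, Marcus and Wise \cite{AMW,AW}, and $p^!$ is Manolache's virtual pull-back \cite{Ma}. Global charts built from framed curves are due to Abouzaid--McLean--Smith \cite{AMS} and Hirschi--Swaminathan \cite{HS}, and we follow their use of Gromov's graph trick. The holomorphicity of $u^*s_i$ for suitable $J$ is observed in \cite[Section 3.1]{DF}, and related classes of $J$ are used in \cite{Pa1,FT}. Our comparison with the algebraic class follows Siebert's strategy \cite{Si} of identifying a limit of graphs with the intrinsic normal cone.

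\section{Logarithmic Compactification of the Moduli Space of Curves}

\subsection{Pseudo-holomorphic maps to quotient stacks}

Let $T$ be a complex torus, $V$ a smooth affine $T$-variety, and $\cA=[V/T]$. A holomorphic map $Y\to\cA$ is a principal $T$-bundle $P\to Y$ with an equivariant map $P\to V$. Let $\fM(\cA)$ be the algebraic stack of connected $n$-pointed nodal curves of genus $g$ with a map to $\cA$.

\begin{definition}
An \emph{$\cA$-structure} on an almost complex manifold $X$ consists of a principal $T$-bundle $Z\to X$ with a connection, and an equivariant pseudo-holomorphic submersion $s:Z\to V$. The almost complex structure on $Z$ is the one defined by the connection. We write $T^{\log}$ for the complex vector bundle $\ker(ds)/T$ on $X$.
\end{definition}

The pull-back of $(Z,s)$ by a pseudo-holomorphic curve is holomorphic. This defines the map $p$ to $\fM(\cA)$.

For a complex manifold $Y$ with a holomorphic map to $\cA$, put
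\begin{equation}\label{eq:W}
W=Y\times_\cA X:=(P\times_VZ)/T.
\end{equation}
Since $s$ is a submersion, $W$ is an almost complex manifold and $W\to Y$ is a pseudo-holomorphic submersion. Its vertical tangent bundle is the pull-back of $T^{\log}$. A pseudo-holomorphic lift to $W$ of a curve $C\to Y$ is the same as a pseudo-holomorphic map $u:C\to X$ together with an isomorphism between the two resulting maps $C\to\cA$.

\begin{example}
If $\cA$ is a point, there is no extra datum. If $\cA=B\C^*$, the structure is a line bundle with connection. If $\cA=[\C/\C^*]^k$, it consists of line bundles $L_i$ with connections, and sections $s_i$ that are jointly transverse to zero and have complex linear covariant derivatives. In this case $c_1(T^{\log})=c_1(X)-\sum c_1(L_i)$.
\end{example}

\begin{example}\label{ex:deg}
Let $T=\{t_1\cdots t_k=1\}\subset(\C^*)^k$ act on $V=\C^k$. An $\cA$-structure on $\cX$ gives a pseudo-holomorphic function $\pi=s_1\cdots s_k$. A \emph{symplectic normal crossing degeneration} is a symplectic manifold $\cX$ with a tame $J$ and such a structure, where $\pi$ is a proper map to a disc $\Delta$. Semistable degenerations of K\"ahler manifolds are examples. So is the usual degeneration of a symplectic sum: take $\pi=xy$ on $N\oplus N^*$ near the double locus, and elsewhere take any tame $J$ for which $\pi$ is pseudo-holomorphic.
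\end{example}

\subsection{Almost complex structures adapted to a divisor}\label{sec:adapted}

We call $J$ \emph{adapted} to $D$ if it is equipped with a $[\C/\C^*]^k$-structure such that $s_i^{-1}(0)=D_i$. Integrable structures for which the $D_i$ are complex are adapted, and so are the structures used in \cite{DF}.

\begin{lemma}\label{lem:adapted}
Let $J_\tau$, $\tau\in[0,1]$, be a path of almost complex structures for which all $D_i$ are almost complex. Then there is an arbitrarily $C^0$-close smooth path of adapted structures. If adapted structures are given on $J_0$ and $J_1$, the path can be chosen to join them.
\end{lemma}

\begin{proof}
Choose line bundles $L_i$ with connections, and sections $s_i$ cutting out $D_i$ whose derivatives along $D_i$ are complex linear. Two choices of $(L_i,s_i)$ for the same $J$ can be joined by a path. Indeed, identify the bundles so that the derivatives agree along $D_i$ and the ratio of the sections is close to $1$ off $D_i$, and interpolate linearly. So these data can be chosen smoothly in $\tau$, and equal to the given data near the end points. Put $\theta_i=\nabla s_i$.

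A structure $J'$ near $J=J_\tau$ has $(1,0)$-forms $\eta+\mu\eta$, for a small $\mu:\Lambda^{1,0}_J\to\Lambda^{0,1}_J$. Suppose that
\begin{equation}\label{eq:mu}
\theta_i^{0,1}-\mu\theta_i^{1,0}=s_i\alpha_i
\end{equation}
for smooth $(0,1)$-forms $\alpha_i$. Then $s_i$ is $J'$-holomorphic for the connection $\nabla-\alpha_i$.

Condition \eqref{eq:mu} is affine in $\mu$, and it is empty where $s_i\ne0$. Let $x$ lie on exactly the divisors $D_i$ with $i\in I$. For $i\in I$, the forms $\theta_i^{1,0}$ are independent at $x$, and the forms $\theta_i^{0,1}$ vanish there. Hence near $x$ there is a solution with $\mu(x)=0$. A fine partition of unity on $X\times[0,1]$ gives a small global solution. Near an end point with a given adapted structure we take $J_\tau$ constant and $\mu=0$.
\end{proof}

\subsection{Framed curves}\label{sec:models}

Until Section \ref{sec:families}, $X$ is closed and has a tame $J$ and an $\cA$-structure. We put $M=\Mbar_{g,n}(X,\beta)$ and $\fM=\fM(\cA)$.

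\begin{definition}\label{def:model}
A \emph{model} consists of the following data.
\begin{enumerate}
\item Auxiliary line bundles with connections on $X$, say $l$ of them. They extend the $\cA$-structure to a structure over $\cA^+=\cA\times(B\C^*)^l$.
\item A product $G$ of general linear groups and a principal $G$-bundle $B\to\fU$. Here $\fU\subset\fM(\cA^+)$ is an open substack containing the image of $M$, and $B$ is a separated algebraic space of finite type.
\item A product $Y_0$ of projective spaces with a linear $G$-action, a smooth $G$-variety $Y$, and an equivariant smooth morphism $Y\to Y_0\times\cA^+$. The action on $\cA^+$ is trivial.
\item An equivariant lift $\iota:\cC\to Y$ of the universal map to $\cA^+$ on the universal curve $\cC\to B$. It must embed each fiber $C_b$ in $Y_0$, with $H^1(C_b,\cO(1))=0$ for the hyperplane bundle of every factor.
\end{enumerate}
We put $W=Y\times_{\cA^+}X$ and write $T^v$ for the vertical tangent bundle of $W\to Y$. Let $\tM$ be the space of pairs $(b,w)$, where $w:C_b\to W$ is a pseudo-holomorphic lift of $\iota$ whose projection to $X$ belongs to $M$. Let $K\subset G$ be the product of the unitary groups.
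\end{definition}

The \emph{standard model} is built as follows. Choose one auxiliary bundle $L_0$ whose curvature form tames $J$; this is possible by approximating $\omega$ by a rational class. A map $C\to\cA^+$ gives line bundles $\cL_a$ on $C$, indexed by a basis of characters of $T\times\C^*$. Among them is the auxiliary bundle $\cL_0$.

On a stable map, $\omega_C(\sum p_j)\otimes\cL_0^3$ is ample, and by Gromov compactness only finitely many multidegrees occur. So for a large power $\mathcal H$ of this bundle, $\mathcal H$ and all $\mathcal H\otimes\cL_a$ are very ample and have no $H^1$. Let $\fU$ be the locus with these properties and the given degrees. Let $B$ parametrize in addition bases of $H^0(\mathcal H)$ and of the $H^0(\mathcal H\otimes\cL_a)$. The bases embed $C$ in a product $Y_0$ of projective spaces, and they identify each $\cL_a$ with the ratio of two hyperplane bundles. These ratios define a $T$-bundle on $Y_0$, and $Y$ is the associated bundle with fiber $V$.

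We use the following linear gluing statement, which underlies the charts of \cite{AMS,HS}.

\begin{fact}\label{fact:linear}
Consider a family of pseudo-holomorphic maps $u$ from nodal curves, continuous in the Gromov topology, and a line bundle $L$ with connection on the target. Where $H^1$ vanishes, the spaces $H^0(C,u^*L\otimes\omega_C(\sum p_j)^{m})$ form a vector bundle, and evaluation of sections is continuous.
\end{fact}

Thus bases can be chosen continuously, and $M\to\fM(\cA^+)$ lifts locally and continuously to the standard $B$. It then lifts to any smooth atlas. For every model, therefore, $\tM\to M$ is a principal $G$-bundle in the orbifold sense.

The space $G/K$ is a convex set of Hermitian forms. A partition of unity gives a $G$-equivariant map $\lambda:\tM\to G/K$, and any two such maps are joined by a segment. Identify $G/K$ with $i\mathfrak k$ by the logarithm. Then $\lambda^{-1}(0)$ is compact, $K$ acts on it with finite stabilizers, and the quotient is $M$.

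\subsection{The compactification}\label{sec:log}

Let $\fB\to\fM$ be a proper representable morphism of algebraic stacks. Put
\[
B_\fB=\fB\times_\fM B,\qquad \tM_\fB=\tM\times_BB_\fB,\qquad M_\fB=\tM_\fB/G.
\]
The space $M_\fB$ is the coarse space of $M\times_\fM\fB$, so it does not depend on the model. It is the quotient by $K$ of a space proper over $\lambda^{-1}(0)$. Hence it is compact and Hausdorff.

We recall the stacks $\fB$ that we need.

\begin{fact}\label{fact:log}
{\rm(i)} Let $\cA=[\C/\C^*]^k$. The stack $\fM_\Gamma$ of basic logarithmic maps to $\cA$ with contact orders $m_{ji}$ is finite and representable over $\fM$, and has pure dimension $3g-3+n$. Its open substack with trivial logarithmic structure parametrizes smooth curves with sections whose divisors are $\sum_jm_{ji}p_j$. For projective $(X,D)$, the stack of stable logarithmic maps is $M\times_\fM\fM_\Gamma$. Its virtual class is the virtual pull-back of $[\fM_\Gamma]$ for the obstruction theory $R\Gamma(C,u^*T^{\log})$ \cite{GS,Chen,AC,ACMW,AW}.

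{\rm(ii)} Let $\cA\to\C$ be as in Example \ref{ex:deg}. The stack $\fN$ of basic logarithmic maps to $\cA$ over $\C$, with zero contact orders, is finite and representable over $\fM$. It is pure-dimensional and flat over $\C$. For $t\ne0$, the fiber $\fN_t$ is the stack of nodal curves. The central fiber has cycle $\sum_\rho m_\rho[\fN_\rho]$, where $\fN_\rho$ is the reduced divisor associated with the rigid tropical curve $\rho$, and $m_\rho$ is the least positive integer by which $\rho$ must be scaled to become integral \cite{GS,ACGS}.
\end{fact}

Finiteness is stated in the references for projective targets. It holds for $\cA$ because, locally on the base, a family of maps to $\cA$ factors through a family of embedded curves in a toric variety $Y$ as above. One can complete $Y$ without changing it near the curves.

\begin{definition}
We put $\Mbar^{\log}_\Gamma(X,D)=M_{\fM_\Gamma}$.
\end{definition}

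For a smooth divisor, a point of this space does not record an ordering of levels, unlike a point of the compactification in \cite{DF}.

\section{Relative Kuranishi Charts and Virtual Pull-Back}

\subsection{Review of gluing}

A space over $S$ is a \emph{rel-$C^\infty$ manifold} if it has charts in $S\times\mathbb R^d$ over $S$ whose transition maps have continuous fiberwise derivatives of all orders. The implicit function theorem holds for such spaces. The following is Swaminathan's form \cite{Sw} of the gluing theorem; see also \cite[Appendix B]{Par}, which includes orientations.

\begin{fact}\label{fact:glue}
Let $N$ be an almost complex manifold and $\cC_S\to S$ a versal family of nodal curves. In the space of pairs $(s,v)$ with $v:C_s\to N$ pseudo-holomorphic, the locus where the linearized operator at $v$ is onto is open. It is naturally a rel-$C^\infty$ manifold over $S$. Its vertical tangent space is the kernel of the linearization, and the complex orientation of this kernel is continuous. Evaluation at smooth points, and composition with pseudo-holomorphic maps $N\to N'$, are rel-$C^\infty$.
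\end{fact}

We use Borel--Moore homology. Equivariant groups are defined by finite-dimensional approximations of the Borel construction. A topological submersion $q:\cT\to B$ with oriented $d$-dimensional fibers satisfies $q^!\Q=\Q[d]$. It therefore defines a pull-back $q^*$ which raises degree by $d$. This pull-back is defined after any base change and commutes with proper push-forward.

\begin{lemma}\label{lem:thom}
Let $q:\cT\to B$ and $q':\cT'\to B$ be such submersions, with smooth fibers. Suppose $\cT'\subset\cT$ is the zero set of a section $f$ of an oriented vector bundle. Suppose that on each fiber $f$ is smooth and transverse to zero, and that the orientations are compatible. Then $f^*\Th\cap q^*\alpha=q'^*\alpha$, where $\Th$ is the Thom class.
\end{lemma}

\begin{proof}
The left side is induced by a morphism $\Q[d']\to q'^!\Q=\Q[d']$ on $\cT'$, that is, by a locally constant function. Restriction to a fiber shows that this function is $1$.
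\end{proof}

\subsection{Thickening}

Fix a model. A \emph{perturbation} consists of a bundle $\cV$ on $Y_0$ and a smooth $K$-equivariant bundle map
\[
\nu:\cV\longrightarrow\mathrm{Hom}^{0,1}(TY_0,T^v)
\]
over $W$. Here $\cV$ is a sum of hyperplane bundles tensored with representations of $K$. The spaces $E_b=H^0(C_b,\cV)$ form a vector bundle $E$ on $B$.

Consider triples $(b,w,f)$, where $w:C_b\to W$ lifts $\iota$, $f\in E_b$, and
\begin{equation}\label{eq:thick}
\overline\partial w+\nu(f)\circ d\iota=0.
\end{equation}
We call a solution \emph{regular} if the linearization in $(w,f)$, with $b$ fixed, is onto. Let $\cT$ be the space of regular solutions, with the Gromov topology. The function $f$ is a section of $E$ over $\cT$. After shrinking $\cT$, its zero set is an open subset of $\tM$.

\begin{prop}\label{prop:chart}
Regularity is an open condition, and $q:\cT\to B$ is a rel-$C^\infty$ manifold with oriented fibers. The section $f$ is rel-$C^\infty$. For each compact subset of $\tM$ there is a perturbation that is regular along it.
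\end{prop}

\begin{proof}
On $\widehat W=W\times_{Y_0}\cV$, replace the almost complex structure $J$ by
\[
J+2J\nu(f)\circ d\mathrm{pr}_{Y_0}.
\]
The added term anticommutes with $J$ and has square zero, so this is again an almost complex structure. The map $\widehat W\to Y$ is still a pseudo-holomorphic submersion. Its pseudo-holomorphic lifts of $\iota$ are exactly the solutions of \eqref{eq:thick}. Since $H^1(C_b,\cV)=0$, a solution is regular if and only if the vertical linearized operator for $\widehat W\to Y$ is onto.

We first show that a given $(b,w)\in\tM$ can be made regular. The cokernel of the linearization is spanned by forms supported away from the nodes. As $C_b$ is embedded in $Y_0$, these are restrictions of sections of $\mathrm{Hom}^{0,1}(TY_0,T^v)$. By the Peter--Weyl theorem we may take the sections from a finite-dimensional $K$-invariant space $R$. Let $\mathbb P(U)$ be a factor of $Y_0$, with tautological section $x$ of $U\otimes\cO(1)$. Put $\cV=R\otimes U\otimes\cO(1)$ and $\nu(r\otimes v)=\langle v,x\rangle|x|^{-2}r$. Then $\nu(r\otimes x)=r$, so $(b,w)$ is regular.

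Now fix a regular solution over $b$. The curve $\iota:C_b\to Y$ may be obstructed, so we thicken $Y$ as well. Apply the preceding construction, without equivariance, to the submersion $Y\to Y_0$. It gives $(\cV',\nu')$ and an almost complex manifold $\widehat Y=Y\times_{Y_0}\cV'$. Since $H^1(C_b,TY_0)=0$, the curve $\iota$, placed in the zero section, is a regular curve in $\widehat Y$.

Lift $\nu'$ to $\widehat W$ by a complex splitting of $T\widehat W\to TY$, and use the lift to modify the almost complex structure on $\widehat W'=\widehat W\times_{Y_0}\cV'$ in the same way. Then $\widehat W'\to\widehat Y$ is a pseudo-holomorphic submersion, and over the zero section it is $\widehat W\to Y$. Our solution is vertically regular and lies over a regular curve. It is therefore a regular curve in $\widehat W'$, and the induced map between the kernels of the two linearizations is onto.

Near $b$, the family $\cC$ is pulled back from a versal family $\cC_S\to S$. By Fact \ref{fact:glue}, the regular curves in $\widehat W'$ and in $\widehat Y$ form rel-$C^\infty$ manifolds over $S$. The map between them is a fiberwise submersion near our solution, hence locally a projection. The family $\iota$ defines a continuous map from $B$ to the space of regular curves in $\widehat Y$. The solutions of \eqref{eq:thick} near ours are the pull-back of the projection by this map. This proves the first assertion, and it uses no smoothness of $B$.

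The section $f$ is determined by its values at finitely many points, so it is rel-$C^\infty$. Finally, a direct sum of perturbations is regular at a point of $\tM$ if one summand is. Openness and compactness now give the last assertion.
\end{proof}

\subsection{The virtual pull-back}

Let $\delta=\mathrm{rk}(T^{\log})(1-g)+c_1(T^{\log})\cdot\beta$. Let $\fB\to\fM$ be proper and representable, and let $\alpha\in H_j^{\BM}(\fB)$.

The morphism $B\to\fM$ is smooth, because the stack of line bundles on nodal curves is smooth over the stack of curves. So $\alpha$ pulls back to a $G$-equivariant class $\alpha_B$ on $B_\fB$. Choose a perturbation regular along $\lambda^{-1}(0)$, and base change $q$ to $B_\fB$. We obtain a $K$-equivariant class
\begin{equation}\label{eq:theta}
\theta(\alpha)=f^*\Th\cap q^*\alpha_B
\end{equation}
on a neighborhood of $\lambda^{-1}(0)$ in $\tM_\fB$.

Pull-back identifies the homology of $M_\fB$ with the $K$-equivariant Borel--Moore homology of $\tM_\fB$. The inverse is cap product with $\lambda^*\Th$, followed by passage to the quotient of $\lambda^{-1}(0)$ by $K$. This inverse needs the class only near $\lambda^{-1}(0)$. We apply it to $\theta(\alpha)$ and call the result
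\[
p^!\alpha\in H_{j+2\delta}(M_\fB).
\]
To check the degree, note that $B\to\fM$ has complex relative dimension $\dim G+l(g-1)$, and $q$ has complex relative dimension $\delta+l(1-g)+\mathrm{rk}E$. Only the restriction of $\alpha$ over an open substack containing $p(M)$ has been used.

\begin{prop}\label{prop:indep}
The class $p^!\alpha$ is independent of the perturbation, of $\lambda$ and of the model.
\end{prop}

\begin{proof}
Let $\nu$ be regular along a compact subset of $\tM$, and let $\nu'$ be another perturbation. Near that subset, $\cT_\nu$ is the zero set of $f'$ in $\cT_{\nu\oplus\nu'}$, and $f'$ is fiberwise transverse because $\nu$ is regular. By Lemma \ref{lem:thom}, $\nu$ and $\nu\oplus\nu'$ give the same class \eqref{eq:theta} there. This proves independence of $\nu$. To compare two maps $\lambda$, take $\nu$ regular along the zero sets of all maps on the segment joining them.

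Two models, labeled $1$ and $2$, have a product model with
\[
B^{12}=B^1\times_\fM B^2,\qquad Y^{12}=Y^1\times_\cA Y^2,\qquad G^{12}=G^1\times G^2.
\]
It suffices to compare model $1$ with the product. The map $B^{12}\to B^1$ is smooth. Its fiber parametrizes the auxiliary line bundles of model $2$ on a fixed curve, together with a point of a $G^2$-torsor. The space $W^{12}$ is a principal $(\C^*)^{l_2}$-bundle over $W^1\times_{Y^1}Y^{12}$. It parametrizes isomorphisms between the two versions of these auxiliary bundles.

Let $\nu^1$ be a regular perturbation for model $1$, and lift it to $W^{12}$ using the connections. Add a perturbation $\nu''$ with values in the tangent spaces of the $(\C^*)^{l_2}$-fibers, chosen to span $H^1(C,\cO)^{l_2}$. The sum is regular. Let $\cT^{12}$ be its thickening, and let $\cT'\subset\cT^{12}$ be the zero set of $f''$.

On $\cT'$ the isomorphisms are holomorphic. So a point of $\cT'$ is a point of $\cT^1$, which determines the additional line bundles, together with a point of the $G^2$-torsor. By Fact \ref{fact:linear}, applied to the target $\widehat W^1$, the space $\cT'$ is an open subset of a principal $G^2$-bundle over $\cT^1$.

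Now regard $\cT^{12}$ as a submersion over $B^1$. Its fibers are smooth, by Fredholm theory on a fixed curve. On each fiber $f''$ is transverse to zero, because the deformations of the additional line bundles fill out $H^1(C,\cO)^{l_2}$. All orientations are the complex ones. By Lemma \ref{lem:thom}, $\theta^{12}(\alpha)$ is the pull-back of $\theta^1(\alpha)$ along the principal $G^2$-bundle $\tM^{12}_\fB\to\tM^1_\fB$. Hence the two classes descend to the same class on $M_\fB$.
\end{proof}

For $\cA$ a point and $\fB=\fM$, we write $[M]^{\vir}=p^![\fM]$.

\begin{theorem}\label{thm:transfer}
The maps $p^!$ have the following properties.
\begin{enumerate}
\item They commute with push-forward along proper representable morphisms $\fB'\to\fB$, and with cap product by cohomology classes on $\fB$.
\item Let $V'\subset V$ be a smooth closed invariant subvariety, $\cA'=[V'/T]$ and $X'=s^{-1}(V')/T$. If $\fB$ maps into $\fM(\cA')$, then $p^!$ agrees with the pull-back defined by $X'$, summed over the classes mapping to $\beta$.
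\item Adding a line bundle to the $\cA$-structure, and replacing $\alpha$ by its pull-back under the smooth map $\fM(\cA\times B\C^*)\to\fM(\cA)$, does not change $p^!\alpha$.
\item Let $\fB$ be pure-dimensional, and let $X$ carry a smooth path of tame structures $J_\tau$ with $\cA$-structures. Then the classes $p^![\fB]$ for different $\tau$ agree in the homology of the moduli space of the whole path.
\item If $X$ is projective, the $\cA$-structure is algebraic and $\fB$ is pure-dimensional, then $p^![\fB]$ is the cycle class of the algebraic virtual pull-back of $[\fB]$ for the obstruction theory $R\Gamma(C,u^*T^{\log})$.
\end{enumerate}
\end{theorem}

Part (1) holds because each operation in the definition has these properties. For (2), restrict a model and a perturbation to $Y\times_\cA\cA'$. The result is a model and a regular perturbation for $X'$, with the same thickening over $B_\fB$. For (3), a model for $\cA\times B\C^*$ is by definition a model for $\cA$. Part (4) is proved next, and part (5) in Section \ref{sec:compare}.

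\subsection{Families}\label{sec:families}

Suppose that an invariant function on $V$ defines a map $\cA\to\C$. Let $X$ be a possibly non-compact manifold with an $\cA$-structure, and suppose that the induced map $\pi:X\to\C$ is proper over a disc $\Delta$. Let $\Lambda\subset\Delta$ be a compact arc, and assume that $J$ is tame near $\pi^{-1}(\Lambda)$.

Closed curves lie in fibers of $\pi$, and the stable maps over $\Lambda$ form a compact space. The construction above uses only a neighborhood of this compact space. It therefore defines $p^!$ on classes supported on the closed subset $\fB_\Lambda\subset\fB$ lying over $\Lambda$, and properties (1)--(3) hold as before.

If $\fB$ is pure-dimensional and flat over $\C$, then all the fiber classes $[\fB_t]$, $t\in\Lambda$, have the same image in $H_*^{\BM}(\fB_\Lambda)$. Hence
\begin{equation}\label{eq:family}
p^![\fB_t]\in H_*(M_{\fB_\Lambda})\quad\text{is independent of }t\in\Lambda.
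\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:transfer}(4)]
After subdividing the path we may assume that one symplectic form tames every $J_\tau$. Extend the path to $\mathbb R$, and then to $\tau\in\C$ by taking the real part. Since each $s_\tau$ is a submersion, the coordinate vector fields of $\C$ have $T$-invariant lifts to $Z\times\C$ which annihilate $s$. Declare their span to be horizontal and complex. This gives an almost complex structure on $X\times\C$ and a connection, and $(s,\tau)$ is then an $(\cA\times\C)$-structure.

The sum of the symplectic form and a large multiple of the area form of $\C$ tames this structure near $X\times[0,1]$. Apply \eqref{eq:family} to $\fB\times\C$, and use (2) to identify the contribution of each fiber.
\end{proof}

\section{Comparison with the Algebraic Virtual Class}\label{sec:compare}

We prove Theorem \ref{thm:transfer}(5). Take the standard model, with $L_0$ algebraic and ample. Then $W\to Y$ is a smooth morphism of varieties. To lighten the notation we write $B$, $\tM$ and $\cT$ for their base changes to $\fB$. Thus $B$ is pure-dimensional.

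By functoriality of virtual pull-backs \cite{Ma}, the algebraic class lifts to $\tM$ as the virtual pull-back of $[B]$ for the obstruction theory $R\Gamma(C,w^*T^v)$. Resolving $w^*T^v$ by sufficiently negative bundles, we represent this complex by equivariant vector bundles $d:F^0\to F^1$ on $\tM$. For $x=(b,w)$ put
\[
\Ob_x=\mathrm{coker}\,d_x=H^1(C_b,w^*T^v).
\]
The relative intrinsic normal cone \cite{BF} defines a cone $\mathsf C\subset F^1$ of pure dimension $\dim B+\mathrm{rk}F^0$, invariant under translation by $dF^0$. The algebraic class is $\Th\cap[\mathsf C]$. We must show that it equals $\theta([\fB])$ on the regular part of $\tM$.

\subsection{Moving the cone to another bundle}

Let $E$ be an oriented continuous vector bundle on an open subset of $\tM$, with linear surjections $E_x\to\Ob_x$. Call $E$ \emph{admissible} if these maps lift locally to continuous bundle maps $\rho:E\to F^1$. Lifts form a convex set. So they exist globally, and equivariantly when $E$ is $K$-equivariant.

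The set $\mathsf C_E=\rho^{-1}(\mathsf C)$ does not depend on $\rho$. The map $\rho+d:E\oplus F^0\to F^1$ is onto, and the preimage of $\mathsf C$ is $\mathsf C_E\times F^0$. Define $[\mathsf C_E]$ by
\[
[\mathsf C_E]\times[F^0]=(\rho+d)^*[\mathsf C].
\]
By homotopy this class does not depend on $\rho$, and
\begin{equation}\label{eq:cone}
\Th\cap[\mathsf C_E]=\Th\cap[\mathsf C].
\end{equation}
The space $\mathsf C_E\times F^0$ is an affine bundle over $\mathsf C$. So $[\mathsf C_E]$ has top degree, and classes of this degree on $\mathsf C_E$, equivariant or not, are determined by their local restrictions.

For a perturbation $\nu$, the Dolbeault class of $\nu(\eta)$ defines a surjection $E_x\to\Ob_x$ at each regular point $x$.

\subsection{Limits of graphs}

Consider the graph $\{(f(y)/t,t):y\in\cT,\ 0<t\le1\}$ in $E\times[0,1]$. Let $\Sigma_f$ be the part of its closure lying over $t=0$. It is a closed subset of $E|_{\tM}$. The boundary of the graph at $t=0$ is a Borel--Moore class $\spe(f)$ on $\Sigma_f$, of the same degree as $q^*[B]$. The closure of the graph is a homology between $\spe(f)$ and the graph of $f$, so
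\begin{equation}\label{eq:sp}
\Th\cap\spe(f)=f^*\Th\cap q^*[B]=\theta([\fB]).
\end{equation}
The class $\spe(f)$ is local, and it is natural under homeomorphisms and continuous bundle isomorphisms.

By \eqref{eq:cone} and \eqref{eq:sp}, it suffices to prove the following statement near each regular point $x$:
\begin{equation}\label{eq:goal}
E\text{ is admissible},\qquad\Sigma_f=\mathsf C_E,\qquad\spe(f)=[\mathsf C_E].
\end{equation}
In the next two lemmas, perturbations need not be equivariant, and need only be defined near $w(C_b)$. Proposition \ref{prop:chart} applies to them locally.

\begin{lemma}\label{lem:stab}
Let $\nu$ be regular at $x$, and let $\nu'$ be any perturbation. Then \eqref{eq:goal} holds near $x$ for $\nu$ if and only if it holds for $\nu\oplus\nu'$.
\end{lemma}

\begin{proof}
Trivialize $E$ and $E'$. The section $f'$ is a fiberwise submersion on $\cT_{\nu\oplus\nu'}$, with zero set $\cT_\nu$. By the implicit function theorem there are rel-$C^\infty$ coordinates $(y,e')\in\cT_\nu\times E'$ in which $f'=e'$. Integrating the fiberwise derivative in $e'$ gives
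\[
f(y,e')=f(y,0)+A(y,e')e'
\]
with $A$ continuous. So the section $(f,f')$ is obtained from the product section $(f(y,0),e')$ by a continuous shear of $E\oplus E'$. The limit set and class of the product section are $\Sigma_f\times E'$ and $\spe(f)\times[E']$.

At a point of $\tM$, the pair $(Ae',e')$ is the derivative of $(f,f')$ along a solution of the linearized equation. Its class in $\Ob$ is therefore zero. It follows that $-A:E'\to E$ is compatible with the maps to $\Ob$, so $E$ is admissible exactly when $E\oplus E'$ is. It also follows that the shear $(e,e')\mapsto(e+Ae',e')$ carries $\mathsf C_E\times E'$ to $\mathsf C_{E\oplus E'}$, together with their classes.
\end{proof}

\begin{lemma}\label{lem:hol}
For each $x=(b,w)$ there is a perturbation, regular at $x$, which satisfies \eqref{eq:goal} near $x$.
\end{lemma}

\begin{proof}
Take a general pencil of hypersurfaces of large degree in $Y_0$. It defines a rational function $\zeta$ with no indeterminacy on $C_b$. The divisor $P=\{\zeta=0\}\cap C_b$ consists of distinct smooth points, and $H^1(C_b,w^*T^v(P))=0$.

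Choose holomorphic vertical vector fields $\xi_1,\dots,\xi_m$ near $w(P)$ whose values span $\bigoplus_{z\in P}T^v_{w(z)}$. Let $\chi$ be a cut-off function on $\C$, equal to $1$ near $0$ and with small support. Put $\kappa=\zeta^{-1}\overline\partial\chi(\zeta)$. The forms $\kappa\otimes\xi_a$ represent the images in $\Ob_x$ of all simple principal parts along $P$, so they span $\Ob_x$.

Let $\cV=\cO(1)^{\oplus m}$, trivialized near $P$ by a global section of $\cO(1)$ that does not vanish on $P$. Put
\[
\nu(f)=\kappa\otimes\sum_af_a\xi_a.
\]
This perturbation is regular at $x$. The form $\kappa$ is $\overline\partial$-closed and is a multiple of $d\bar\zeta$, and the $\xi_a$ are holomorphic and vertical. Hence $\nu$ satisfies the Maurer--Cartan equation, and the almost complex structure on $\widehat W$ is integrable.

Thus $\widehat W\to Y$ is a holomorphic submersion, and $W\subset\widehat W$ is the transverse zero set of the tautological section of $\cV$. The thickening $\cT$ is an open subset of the Douady space of lifts to $\widehat W$. These lifts are unobstructed, so $\cT$ is a complex space smooth over $B$. The section $f$ is holomorphic, and its zero scheme is $\tM$.

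On a curve in $W$ we have the exact sequence
\[
0\longrightarrow T^v\longrightarrow T_{\widehat W/Y}\longrightarrow\cV\longrightarrow0,
\]
whose last two terms have no $H^1$. It identifies $R\Gamma(T^v)$ with $df:T_{\cT/B}\to E$. This is an identification of obstruction theories. Indeed, given a lift to $W$ over an Artin ring and a small extension of the ring, extend the lift to $\widehat W$. The obstruction to extending it within $W$ is the image of the resulting value of $f$ under the connecting map $H^0(\cV)\to H^1(T^v)$. Up to sign, this connecting map is the map $E_x\to\Ob_x$ defined by $\nu$.

It follows that $E$ is admissible, with holomorphic lifts $\rho$. By \cite{BF}, the normal cone of $\tM$ in $\cT$ is $\mathsf C_E$, with cycle $[\mathsf C_E]$. Finally, for a holomorphic section the limit of the graphs is the normal cone, both as a set and as a cycle \cite[Remark 5.1.1]{Fu}.
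\end{proof}

Let $\nu$ be the global perturbation, and let $\nu^h$ be given by Lemma \ref{lem:hol}. Apply Lemma \ref{lem:stab} first to $\nu^h$ and $\nu^h\oplus\nu$, and then to $\nu$ and $\nu\oplus\nu^h$. This gives \eqref{eq:goal} for $\nu$ near $x$, and completes the proof of Theorem \ref{thm:transfer}.

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Adapted tame structures exist by Lemma \ref{lem:adapted}. The compact space and its open subset were described in Section \ref{sec:log}. Define
\[
[\Mbar^{\log}_\Gamma(X,D)]^{\vir}=p^![\fM_\Gamma].
\]
Its real dimension is $2(3g-3+n+\delta)$, which is the stated number. If $m_{ji}>0$, the $i$-th section vanishes at $p_j$. Hence evaluation at $p_j$ takes values in $D(j)$.

Suppose that two pairs are deformation equivalent. By Lemma \ref{lem:adapted}, any adapted tame structures on them are joined by a path of adapted structures, each tamed by the corresponding $\omega_\tau$. The evaluation and stabilization maps are continuous on the moduli space of the path. So (a) follows from Theorem \ref{thm:transfer}(4). Part (b) follows from Theorem \ref{thm:transfer}(5) and Fact \ref{fact:log}(i).
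\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
Use the stack $\fN$ of Fact \ref{fact:log}(ii), and let $\Lambda$ be the segment from $0$ to $t$. Define $\Mbar^{\log}_\rho(X_0,\beta)=M_{\fN_\rho}$, with virtual class $p^![\fN_\rho]$. Only finitely many $\fN_\rho$ meet the finite type stack $\fU$. By \eqref{eq:family} and Theorem \ref{thm:transfer}(1),
\[
p^![\fN_t]=p^![\fN_0]=\sum_\rho m_\rho\,p^![\fN_\rho]
\]
in the homology of $M_{\fN_\Lambda}$.

For $t\ne0$, the subvariety $\{z_1\cdots z_k=t\}\subset\C^k$ is a free $T$-orbit, so its quotient stack is a point. By Theorem \ref{thm:transfer}(2), the left side is the sum of the absolute virtual classes of $X_t$. Pushing forward gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lef}]
Let $\cA=[\C/\C^*]$. In genus zero, let $\mathfrak P\subset\fM(B\C^*)$ be the open substack on which the line bundle $\cL$ has non-negative degree on every component. It contains the image of $M$. The spaces $H^0(C,\cL)$ form a vector bundle $\mathsf H$ on $\mathfrak P$. The part $\mathfrak H$ of $\fM(\cA)$ lying over $\mathfrak P$ is the total space of $\mathsf H$. Its zero section $\mathfrak Z$ satisfies
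\begin{equation}\label{eq:zero}
[\mathfrak Z]=e(\mathsf H)\cap[\mathfrak H].
\end{equation}
By Theorem \ref{thm:transfer}(2) with $V'=\{0\}$, followed by (3), the class $p^![\mathfrak Z]$ is the sum of the virtual classes of $D$.

We claim that $p^![\mathfrak H]=[M]^{\vir}$. Take the standard models for $\cA$ and $B\C^*$ with the same group $G$, restricted over $\mathfrak P$. Mark the first with a prime. Then $Y'\to Y$ is a line bundle, $B'\to B$ is the vector bundle $\mathsf H$, and $W'=W$.

A perturbation for $W\to Y'$ is also one for $W\to Y$. Its values are vertical over $Y'$, so a thickened lift of a curve in $Y$ projects to a holomorphic curve in $Y'$. The two problems therefore have the same solutions. Since $H^1(C,\cL)=0$, regularity for the first implies regularity for the second. So they have the same thickening, and $\cT\to B$ is the composition of the oriented submersions $\cT\to B'\to B$. Hence $p^![\mathfrak H]$ equals the pull-back of $[\mathfrak P]$ for the $B\C^*$-structure, which is $[M]^{\vir}$ by (3). Applying $p^!$ to \eqref{eq:zero} now gives the formula.

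The right side of the formula involves only the $B\C^*$-structure. Such structures exist for every tame $J$, and $e(\mathsf H)$ is a class on $\mathfrak P$. By (1) and (4), the resulting invariants depend only on $(X,\omega,L)$. In $\C P^N$ they are thus the same for a symplectic hypersurface and for an algebraic one of the same degree. By (5), the invariants of the latter are its algebraic Gromov--Witten invariants.
\end{proof}

We end with the counterpart, in all genera, of the moduli spaces of curves inside a divisor that are used in \cite{DF}. Let $L$ be a line bundle with connection on a closed symplectic manifold $X$. Let $A=(a_1,\dots,a_n)$ be integers with sum $c_1(L)\cdot\beta$. Marcus and Wise \cite{MW} construct a stack $\mathfrak D_A$, proper and representable over the Picard stack $\fM(B\C^*)$. It compactifies the locus of smooth curves on which $\cL\cong\cO(\sum a_jp_j)$. Thus $M_{\mathfrak D_A}$ compactifies the space of smooth curves $u$ for which $u^*L$ has a meromorphic section with divisor $\sum a_jp_j$, taken up to scale. We give it the virtual class $p^![\mathfrak D_A]$.

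\begin{cor}\label{cor:DR}
The push-forward of $p^![\mathfrak D_A]$ to $M=\Mbar_{g,n}(X,\beta)$ is $p^*\mathsf P^g_{g,A}\cap[M]^{\vir}$, where $\mathsf P^g_{g,A}$ is Pixton's tautological class on the Picard stack.
\end{cor}

\begin{proof}
By the main theorem of \cite{BHPSS}, the push-forward of $[\mathfrak D_A]$ to the Picard stack is the cap product of $\mathsf P^g_{g,A}$ with the fundamental class. Apply Theorem \ref{thm:transfer}(1) and (3).
\end{proof}

\begin{thebibliography}{BHPSS}

\bibitem[AC]{AC} D.~Abramovich and Q.~Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs II}, Asian J. Math. 18 (2014).

\bibitem[ACGS]{ACGS} D.~Abramovich, Q.~Chen, M.~Gross and B.~Siebert, \emph{Decomposition of degenerate Gromov--Witten invariants}, Compos. Math. 156 (2020).

\bibitem[ACMW]{ACMW} D.~Abramovich, Q.~Chen, S.~Marcus and J.~Wise, \emph{Boundedness of the space of stable logarithmic maps}, J. Eur. Math. Soc. 19 (2017).

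\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[AMW]{AMW} D.~Abramovich, S.~Marcus and J.~Wise, \emph{Comparison theorems for Gromov--Witten invariants of smooth pairs and of degenerations}, Ann. Inst. Fourier 64 (2014).

\bibitem[AW]{AW} D.~Abramovich and J.~Wise, \emph{Birational invariance in logarithmic Gromov--Witten theory}, Compos. Math. 154 (2018).

\bibitem[BF]{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem[BHPSS]{BHPSS} Y.~Bae, D.~Holmes, R.~Pandharipande, J.~Schmitt and R.~Schwarz, \emph{Pixton's formula and Abel--Jacobi theory on the Picard stack}, Acta Math. 230 (2023).

\bibitem[Ch]{Chen} Q.~Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs I}, Ann. of Math. 180 (2014).

\bibitem[DF]{DF} A.~Daemi and K.~Fukaya, \emph{Monotone Lagrangian Floer theory in smooth divisor complements: I}, arXiv:1808.08915.

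\bibitem[FMZ]{FMZ} M.~Farajzadeh-Tehrani, M.~McLean and A.~Zinger, \emph{Normal crossings singularities for symplectic topology}, Adv. Math. 339 (2018).

\bibitem[FT]{FT} M.~Farajzadeh-Tehrani, \emph{Pseudoholomorphic curves relative to a normal crossings symplectic divisor: compactification}, Geom. Topol. 26 (2022).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[FZ]{FZ} M.~Farajzadeh-Tehrani and A.~Zinger, \emph{On symplectic sum formulas in Gromov--Witten theory}, arXiv:1404.1898.

\bibitem[GS]{GS} M.~Gross and B.~Siebert, \emph{Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. 26 (2013).

\bibitem[HS]{HS} A.~Hirschi and M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. 30 (2024).

\bibitem[Io]{Io} E.-N.~Ionel, \emph{GW invariants relative to normal crossing divisors}, Adv. Math. 281 (2015).

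\bibitem[IP]{IP} E.-N.~Ionel and T.~Parker, \emph{Relative Gromov--Witten invariants}, Ann. of Math. 157 (2003).

\bibitem[LR]{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).

\bibitem[LT]{LT} J.~Li and G.~Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999).

\bibitem[Ma]{Ma} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem[MW]{MW} S.~Marcus and J.~Wise, \emph{Logarithmic compactification of the Abel--Jacobi section}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[Par]{Par} J.~Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

\bibitem[Pa1]{Pa1} B.~Parker, \emph{Holomorphic curves in exploded manifolds: compactness}, Adv. Math. 283 (2015).

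\bibitem[Pa2]{Pa2} B.~Parker, \emph{Holomorphic curves in exploded manifolds: virtual fundamental class}, Geom. Topol. 23 (2019).

\bibitem[Si]{Si} B.~Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier 49 (1999).

\bibitem[Sw]{Sw} M.~Swaminathan, \emph{Rel-$C^\infty$ structures on Gromov--Witten moduli spaces}, J. Symplectic Geom. 19 (2021).

\end{thebibliography}

\end{document}
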